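\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\begin{center}
{\LARGE\bf Eigenfunctions of polygons:\\[4pt] Plane waves or no closed form\footnote{Math. classification: 35J05, 35P05, 12H05, 32D15\\
Keywords: Helmholtz equation, polygons, differential transcendence, periods}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the algebraic differential equations satisfied by the Laplace eigenfunctions of plane polygons and of closed flat surfaces with cone points. We show that an eigenfunction is either a finite sum of plane waves, or it satisfies no such equation apart from the consequences of the Helmholtz equation. In the case of Dirichlet conditions it follows that the ground state has a closed form, in the sense of differential algebra, only for rectangles and the three triangles of Lam\'e. In the case of several eigenfunctions we prove that their derivatives are algebraically independent as soon as they are linearly independent modulo exponential polynomials.
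\end{abstract}

\section{Introduction}

The theory of heat and of vibrating membranes has left us with a very short list of polygons whose Laplace eigenfunctions can be written down. It consists of the rectangles and of the triangles with angles
\begin{equation}\label{lame}
\Big(\frac\pi3,\frac\pi3,\frac\pi3\Big),\qquad
\Big(\frac\pi2,\frac\pi4,\frac\pi4\Big),\qquad
\Big(\frac\pi2,\frac\pi3,\frac\pi6\Big).
\end{equation}
The list goes back to Lam\'e \cite{Lame}, see also \cite{Pinsky,Berard}, and in all these cases the eigenfunctions are trigonometric. For any other polygon, for instance the regular hexagon or the L-shaped membrane, no formula for the ground state has been found, see the surveys \cite{KS,GN}. It is known that the list cannot be enlarged with trigonometric functions \cite{McCartin}, nor with functions analytic in the whole plane \cite{Rowlett}. This leaves open whether it can be enlarged with Bessel, hypergeometric, elliptic or other special functions, which can have the right kind of branching at a corner. In this paper we show that it cannot. We use the language of differential fields, which treats all these functions and their compositions at once.

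\subsection{Main statement}

An analytic function on a connected open set is called \emph{differentially algebraic} if, together with its partial derivatives of all orders, it generates a field of finite transcendence degree over $\C$. This is the meaning that we give to the words \emph{closed form}. The class contains the elementary functions, all holonomic functions (Bessel, hypergeometric, Appell, and so on, with fixed parameters), elliptic and theta functions, modular forms and the Painlev\'e transcendents. It is closed under algebraic operations, differentiation, integration of closed one-forms, composition and inversion. See \cite{Rubel} for a survey of the case of one variable.

By a \emph{polygon} we mean a bounded connected open set $P\subset\R^2$ whose boundary is a finite union of disjoint simple closed polygonal curves. It need not be convex, and its angles are arbitrary. An \emph{eigenfunction} of $P$ is a non-zero solution $u\in H^1(P)$ of
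\begin{equation}\label{helm}
\Delta u+\lambda u=0,\qquad \lambda>0,
\end{equation}
which satisfies on each side either the Dirichlet or the Neumann condition. By a \emph{flat surface} we mean a closed connected oriented surface $S$ with a Euclidean metric which has finitely many cone points, of arbitrary angles. Its eigenfunctions are the non-zero solutions of \eqref{helm} on the complement $S^\circ$ of the cone points such that $u$ and $\nabla u$ are square integrable. All functions are complex valued.

We fix a disc $\Omega$ in $P$ or in $S^\circ$, with Euclidean coordinates $(x,y)$, and we write
$$
z=x+iy,\qquad \partial=\frac{\partial}{\partial z},\qquad \dbar=\frac{\partial}{\partial\bar z}.
$$
An \emph{exponential polynomial} is a finite sum of functions $Q(x,y)e^{ax+by}$, with $Q$ a polynomial and $a,b\in\C$. It is \emph{trigonometric} if it is a linear combination of plane waves $e^{i(k_1x+k_2y)}$, $(k_1,k_2)\in\R^2$. Let $\cM$ be the field of meromorphic functions of $(x,y)\in\C^2$, that is, the quotient field of the ring of entire functions.

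\begin{theo}\label{main}
Let $u$ be an eigenfunction of a polygon or of a flat surface, and assume that $u$ is not trigonometric. Then the functions
\begin{equation}\label{jets}
u,\qquad \partial^ju,\qquad \dbar^ju,\qquad j=1,2,3,\ldots
\end{equation}
are algebraically independent over $\cM$. Consequently, every differential polynomial with coefficients in $\cM$ which vanishes at $u$ lies in the differential ideal generated by \eqref{helm}, and $u$ is not differentially algebraic.
\end{theo}

The trigonometric eigenfunctions are easy to list, and so Theorem \ref{main} answers the question raised above. Let $G$ be the group generated by the reflections in the lines which contain the sides of $P$. If $G$ is discrete, its mirrors cut the plane into congruent chambers, and we denote by $m(P)$ the number of chambers contained in $P$. Otherwise we put $m(P)=\infty$.

\begin{coro}\label{dirichlet}
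Consider the Dirichlet problem on a polygon $P$.
\begin{enumerate}
\item The ground state is differentially algebraic if and only if $P$ is a rectangle or one of the triangles \eqref{lame}. These are the polygons with $m(P)=1$.
\item If $m(P)<\infty$, the differentially algebraic eigenfunctions are the odd extensions of the Dirichlet eigenfunctions of one chamber. Counted with multiplicity, they have density $1/m(P)$ in the spectrum.
\item If $m(P)=\infty$, no eigenfunction is differentially algebraic.
\end{enumerate}
\end{coro}

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Polygon & $m(P)$ & Ground state in closed form\\ \hline
Rectangles and the triangles \eqref{lame} & $1$ & yes\\ \hline
Rhombus with angles $\pi/3$, $2\pi/3$ & $2$ & no\\ \hline
L-shape made of three squares & $3$ & no\\ \hline
Regular hexagon & $6$ & no\\ \hline
Regular $n$-gon, $n=5$ or $n\geq7$ & $\infty$ & no\\ \hline
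Any polygon with an angle outside $\pi\mathbb{Q}$ & $\infty$ & no\\ \hline
\end{tabular}
\caption{The Dirichlet problem}
\label{tab}
\end{table}

Some cases are collected in Table \ref{tab}. We obtain Theorem \ref{main} from a statement about all the eigenfunctions together. Let $\cD$ be the $\C$-vector space of functions on $\Omega$ spanned by the eigenfunctions and their partial derivatives of all orders. For a polygon we allow here all choices of Dirichlet and Neumann sides.

\begin{theo}\label{joint}
Let $f_1,\ldots,f_r\in\cD$, and assume that no non-trivial $\C$-linear combination of them is an exponential polynomial. Then $f_1,\ldots,f_r$ are algebraically independent over $\cM$.
\end{theo}

For example, the members of any Dirichlet eigenbasis of the regular pentagon are algebraically independent. Our results concern finite formulas. They do not exclude infinite series, such as the Fourier--Bessel expansion at a corner, or general integral representations. We do not treat Robin conditions or polytopes of higher dimension.

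\subsection{Motivation}

The closest earlier results are the following two. McCartin \cite{McCartin} showed that rectangles and the triangles \eqref{lame} are the only polygons with a complete set of trigonometric eigenfunctions. Rowlett, Blom, Nordell, Thim and Vahnberg \cite{Rowlett} proved, in every dimension, that the Dirichlet ground state of a polytope extends analytically to the whole space only if the polytope is an alcove. Branching at the corners, however, is no obstacle to a closed form. The eigenfunctions $J_\nu(\sqrt\lambda\,r)\sin\nu\theta$ of a circular sector are branched when $\nu\notin\Z$, and the Green function of the Laplacian of \emph{every} simply connected polygon is differentially algebraic, by the Schwarz--Christoffel formula. To our knowledge, it was not known for any polygon that its ground state is not differentially algebraic.

The same question appears in physics. Richens and Berry \cite{RB} introduced the pseudointegrable billiards, which have two constants of motion but invariant surfaces of higher genus, and studied their quantization. Impenetrable particles on a line lead to the Dirichlet problem on a simplex, which has been solved for the masses attached to reflection groups, see for instance \cite{OJ}. Two such particles with masses $m_1,m_2$ in a box give a right triangle whose legs have the ratio $\sqrt{m_1/m_2}$. By Corollary \ref{dirichlet} their ground state has a closed form exactly when $m_1/m_2\in\{1/3,1,3\}$.

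Our proof combines several known ideas. The continuation of solutions of \eqref{helm} to two complex variables by means of the Riemann function is due to Vekua \cite{Vekua}. Assier and Shanin \cite{AS} described the branches of this continuation by Green's integrals, for wave fields on branched coverings of the plane. The closed one-form with a spectral parameter that we integrate is the basic object of the method of Fokas for polygons \cite{Fokas}, and periods of Green's form play a similar role for Maass forms in the work of Lewis and Zagier \cite{LZ}. The principle that algebraic relations among integrals come from linear ones is that of the Ostrowski--Kolchin theorem \cite{Kolchin}. What we add are Propositions \ref{vanishing} and \ref{span}: the periods vanish only for exponential polynomials, and otherwise they are numerous enough to rule out every algebraic relation.

\section{Preliminaries}

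\subsection{From polygons to flat surfaces}\label{unfold}

Let $P$ have $s$ sides. Take copies $P_\epsilon$ of its closure, indexed by $\epsilon\in(\Z/2\Z)^s$, and glue $P_\epsilon$ to $P_{\epsilon'}$ along the $j$-th side whenever $\epsilon$ and $\epsilon'$ differ exactly in the $j$-th entry. We orient the copies according to the parity of $\sum_j\epsilon_j$. The result is a flat surface $S$, whose cone points lie over the vertices. Let $u$ be an eigenfunction of $P$ and let $J$ be its set of Dirichlet sides. By the reflection principle, the function which equals $(-1)^{\sum_{j\in J}\epsilon_j}u$ on $P_\epsilon$ is an eigenfunction of $S$. It is therefore enough to prove Theorems \ref{main} and \ref{joint} for flat surfaces.

\subsection{Holonomy of a flat surface}

Let $\tS$ be the universal cover of $S^\circ$ and let $\Pi$ be its group of deck transformations. We lift $\Omega$ to $\tS$, and we regard eigenfunctions as $\Pi$-invariant functions on $\tS$. The coordinate on $\Omega$ extends to a local isometry $z:\tS\to\C$, the developing map, and
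$$
z(hp)=a_hz(p)+\tau_h,\qquad |a_h|=1,\quad \tau_h\in\C,\quad h\in\Pi .
$$
The motion $z\mapsto a_hz+\tau_h$ is the holonomy of $h$. We need the normal subgroups
$$
\Pi_1=\{h\in\Pi\mid a_h=1\},\qquad \Pi_0=\{h\in\Pi_1\mid\tau_h=0\},
$$
and the group of translations $T=\{\tau_h\mid h\in\Pi_1\}\cong\Pi_1/\Pi_0$. For $h\in\Pi$ and $k\in\Pi_1$ we have $\tau_{hkh^{-1}}=a_h\tau_k$, and so $a_hT=T$. The group $T$ need not be discrete. We fix a base point $p_0\in\tS$.

\begin{prop}\label{geometry}
The following statements hold.
\begin{enumerate}
\item Every eigenfunction $u$ is bounded, and the integrals of $|\nabla u|$ over the straight segments of length one in $\tS$ are bounded.
\item There is a set $F\subset\tS$ with $\Pi F=\tS$ whose points are joined to $p_0$ by paths of bounded length. For each eigenfunction $u$, the integrals of $|\nabla u|$ over these paths are bounded.
\item For every $p\in\tS$, the straight ray from $p$ is defined for all times in all but countably many directions.
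\item The group $T$ contains a lattice $\Lambda$ of $\C$.
\end{enumerate}
\end{prop}

\begin{proof}
Take polar coordinates $(r,\theta)$ at a cone point of angle $2\pi/\nu$. Since $\nabla u$ is square integrable, separation of variables gives
$$
u=\sum_{n\in\Z}\alpha_nJ_{|n|\nu}(\sqrt\lambda\,r)e^{in\nu\theta}.
$$
For $t\leq1$ and $\mu\geq0$, the function $J_\mu(t)$ is a constant multiple of $t^\mu j_\mu(t)$, with $\frac12\leq j_\mu\leq1$ and $|j_\mu'|\leq1$. Hence, for a small $r_0$ and $r\leq r_0$, the $n$-th term is at most $C(r/r_0)^{|n|\nu}$, and its gradient is at most $C(1+|n|/r)(r/r_0)^{|n|\nu}$. It follows that $u$ is bounded and that $|\nabla u|\leq Cr^{\delta-1}$ near the cone point, for some $0<\delta\leq1$.

Fix small disjoint discs around the cone points. A straight segment of length one, parametrized by arc length $t$, meets these discs in a bounded number of intervals. On each of them $r\geq|t-t_0|$ for some $t_0$. This proves 1. Any point of $S^\circ$ can be reached from the image of $p_0$ by a path of bounded length in a fixed compact subset of $S^\circ$, followed if necessary by a radial segment in one of the discs. The end points of the lifts of these paths form a set $F$ as in 2.

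The preimage in $\tS$ of the punctured discs has countably many components, and $z$ maps each of them onto a punctured disc. A ray from $p$ which is not defined for all times points to the centre of one of these. This proves 3.

By 3 the set $z(\tS)$ is dense in $\C$. By 2 it is the union of the images of the bounded set $z(F)$ under the holonomy group. If all $a_h$ are $\pm1$, then $T$ has index at most two in this group. The translates of a bounded set by $T$ are then dense, and so $T$ spans $\C$ over $\R$. Otherwise, the holonomy of some $h$ is a rotation with $a_h\notin\R$. By the same density, its centre is moved by the holonomy of some $k\in\Pi$. The holonomies of $h$ and $khk^{-1}$ are rotations with the same angle and different centres, so they differ by a translation $\tau\neq0$. We take $\Lambda=\Z\tau+\Z a_h\tau$.
\end{proof}

\subsection{Plane waves}

For an eigenvalue $\lambda$ we put $\kappa=\sqrt\lambda$ and $c=i\kappa/2$. Equation \eqref{helm} becomes
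\begin{equation}\label{helm2}
\partial\dbar u=c^2u .
\end{equation}
The operator $D=c^{-1}\partial$ is invertible on the solutions of \eqref{helm2}, with inverse $D^{-1}=c^{-1}\dbar$. For $\xi\in\C^*$ let
$$
e_\xi(z,w)=\exp\big(c(\xi z+\xi^{-1}w)\big),\qquad e_\xi(z)=e_\xi(z,\bar z).
$$
The function $e_\xi(z)$ solves \eqref{helm2} and $De_\xi=\xi e_\xi$. We use the same name for its pull-back to $\tS$. For $|\xi|=1$ it is the plane wave with wave vector $\kappa\bar\xi\in\C=\R^2$. In general, if $|\zeta|=1$ and $\xi\zeta=\rho e^{i\theta}$, then
\begin{equation}\label{modulus}
\log|e_\xi(t\zeta)|=-\frac{\kappa t}{2}\,(\rho-\rho^{-1})\sin\theta,\qquad t\in\R .
\end{equation}

\begin{prop}\label{exppoly}
A solution $f$ of \eqref{helm2} on $\Omega$ is an exponential polynomial if and only if $Q(D)f=0$ for some non-zero Laurent polynomial $Q$. An eigenfunction with this property is trigonometric.
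\end{prop}

\begin{proof}
An analytic function is an exponential polynomial if and only if its partial derivatives span a space of finite dimension, as one sees by solving linear systems with constant coefficients. For our $f$ this space is spanned by the $D^jf$, $j\in\Z$, and the first statement follows.

Let the eigenfunction $u$ agree on $\Omega$ with an exponential polynomial $f$. By analytic continuation $u=f\circ z$ on $\tS$. Since $u$ is bounded and $z(\tS)$ is dense, $f$ is bounded in the plane. The translates of $f$ span a finite dimensional space, on which $\R^2$ acts by isometries of the supremum norm. This representation is a sum of unitary characters, and so $f$ is trigonometric.
\end{proof}

\section{Periods of eigenfunctions}\label{periods}

If $u$ and $v$ solve \eqref{helm2}, then Green's form $v\,\partial u\,dz+u\,\dbar v\,d\bar z$ is closed. Its formation commutes with orientation preserving isometries. Taking for $u$ an eigenfunction and $v=e_\xi^{-1}=e_{-\xi}$, we get the closed one-form
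\begin{equation}\label{eta}
\eta(u,\xi)=e_\xi^{-1}\big(\partial u\,dz-c\,\xi^{-1}u\,d\bar z\big)
\end{equation}
on $\tS$. In order to treat derivatives as well, we consider Laurent polynomials $\bu=\sum_j\xi^ju_j$ whose coefficients $u_j$ lie in the eigenspace of $\lambda$. We define
$$
\bu(D)=\sum_jD^ju_j,\qquad
\eta(\bu,\xi)=\sum_j\xi^j\eta(u_j,\xi),\qquad
\bu^h=\sum_j\xi^ja_h^{-j}u_j\quad(h\in\Pi).
$$
Every element of $\cD$ is a finite sum of functions $\bu(D)$ with different eigenvalues. From $u_j\circ h=u_j$ and $e_\xi\circ h=e_\xi(\tau_h)\,e_{a_h\xi}$ we get
\begin{equation}\label{pullback}
h^*\eta(\bu,\xi)=e_\xi(\tau_h)^{-1}\,\eta(\bu^h,a_h\xi).
\end{equation}
In particular $\eta(\bu,\xi)$ is invariant under $\Pi_0$. The \emph{periods} of $\bu$ are the integrals
$$
\varpi_g(\bu,\xi)=\int_p^{gp}\eta(\bu,\xi),\qquad g\in\Pi_0 .
$$
They are independent of $p\in\tS$, additive in $g$, and holomorphic in $\xi\in\C^*$. Integrating from $hp$ to $hgp$ and using \eqref{pullback}, we find
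\begin{equation}\label{conjugate}
\varpi_{hgh^{-1}}(\bu,\xi)=e_\xi(\tau_h)^{-1}\,\varpi_g(\bu^h,a_h\xi),\qquad h\in\Pi .
\end{equation}

\subsection{Analytic continuation}

We regard $\tS\times\tS$ as a connected complex surface, with the local coordinates
$$
z=z(p),\qquad w=\overline{z(q)}
$$
at a point $(p,q)$. The diagonal is locally given by $w=\bar z$, and a holomorphic function which vanishes on an open piece of it is zero. All contour integrals below are taken over $|\xi|=1$.

\begin{prop}\label{continuation}
Let $f=\bu(D)$. There is a holomorphic function $\hat f$ on $\tS\times\tS$ such that $\hat f(p,p)=f(p)$ and
\begin{equation}\label{monodromy}
\hat f(gp,q)=\hat f(p,q)+\oint\varpi_g(\bu,\xi)\,e_\xi(z,w)\,\frac{d\xi}{2\pi i\xi},\qquad g\in\Pi_0 .
\end{equation}
\end{prop}

\begin{proof}
For an eigenfunction $u$ we set
\begin{equation}\label{riemann}
\hat u(p,q)=u(q)+\oint e_\xi(z,w)\Big(\int_q^p\eta(u,\xi)\Big)\frac{d\xi}{2\pi i\xi}.
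\end{equation}
This is a version of the formula of Riemann and Vekua, and we check it directly. The contour integral picks out the constant term of a Laurent series in $\xi$. The derivative of \eqref{riemann} with respect to $\overline{z(p)}$ is the constant term of
$$
-c\,u(p)\,\xi^{-1}\exp\big(c\,\xi^{-1}(\overline{z(q)}-\overline{z(p)})\big),
$$
which is zero. The derivative with respect to $z(q)$ is the constant term of
$$
\partial u(q)-\partial u(q)\exp\big(c\,\xi(z(p)-z(q))\big),
$$
which is also zero. Thus $\hat u$ is holomorphic. The equality $\hat u(p,p)=u(p)$ and formula \eqref{monodromy} for $\bu=u$ are clear from \eqref{riemann}.

For $f=D^ju$ we apply to $\hat u$ the operator $(c^{-1}\partial/\partial z)^j$ if $j\geq0$, and $(c^{-1}\partial/\partial w)^{-j}$ if $j<0$. It commutes with $(p,q)\mapsto(gp,q)$, because $g$ preserves $z$, and it multiplies $e_\xi(z,w)$ by $\xi^j$. The general case follows by linearity.
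\end{proof}

\section{Proof of Theorems \ref{main} and \ref{joint}}

The points $(p,p)$ and $(gp,p)$, $g\in\Pi_0$, have the same coordinates. An algebraic relation over $\cM$ among elements of $\cD$ therefore remains true when we add to them the integrals in \eqref{monodromy}. We will prove that, for $f_1,\ldots,f_r$ as in Theorem \ref{joint}, the values of these integrals at any given point form a Zariski dense subgroup of $\C^r$. The main step is to find out when all the periods are zero.

\subsection{Vanishing periods}

In this subsection we fix an eigenvalue $\lambda$, a finite dimensional subspace $V$ of its eigenspace and an integer $d\geq0$. Let $W$ be the space of polynomials $\bv=\sum_{j=0}^d\xi^jv_j$, $v_j\in V$, whose periods are all identically zero. We give it the norm $\|\bv\|^2=\sum_j\|v_j\|^2_{L^2}$. By \eqref{conjugate}, the maps $\bv\mapsto\bv^h$ send $W$ to itself, and they preserve the norm. Let
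$$
Z=\{\xi\in\C^*\mid e_\xi(\tau)=1\ \text{ for all }\tau\in T\}.
$$
Since $T$ contains the lattice $\Lambda$, formula \eqref{modulus} shows that $|\xi|=1$ for $\xi\in Z$. The wave vector $\kappa\bar\xi$ then belongs to the lattice
$$
\Lambda^*=\{k\in\R^2\mid k\cdot\tau\in2\pi\Z\ \text{ for all }\tau\in\Lambda\}.
$$
Hence $Z$ is a finite subset of the unit circle. From $a_hT=T$ we get $a_hZ=Z$.

\begin{prop}\label{primitive}
For $\bv\in W$ and $\xi\in\C^*\setminus Z$ there is a unique $\Pi_1$-invariant function $\phi_\bv(\cdot,\xi)$ on $\tS$ such that
\begin{equation}\label{defphi}
d\big(e_\xi^{-1}\phi_\bv\big)=\eta(\bv,\xi).
\end{equation}
It is linear in $\bv$. It is meromorphic in $\xi\in\C^*$, with poles only in $Z$, and the orders of the poles are bounded independently of the point of $\tS$. Moreover,
\begin{equation}\label{equivariance}
\phi_\bv(hp,\xi)=\phi_{\bv^h}(p,a_h\xi),\qquad h\in\Pi .
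\end{equation}
\end{prop}

\begin{proof}
For $h\in\Pi_1$ write $\chi_h=e_\xi(\tau_h)^{-1}$. We are looking for a primitive $\psi$ of $\eta(\bv,\xi)$ with $\psi\circ h=\chi_h\psi$ for all $h\in\Pi_1$. There is at most one, because $\chi_h\neq1$ for some $h$. Let $\psi_0(p)=\int_{p_0}^p\eta(\bv,\xi)$. By \eqref{pullback},
$$
b_h=\psi_0\circ h-\chi_h\psi_0
$$
is constant on $\tS$. It is holomorphic in $\xi$, and $b_{hk}=\chi_hb_k+b_h$. For $g\in\Pi_0$ we have $\chi_g=1$ and $b_g=\varpi_g(\bv,\xi)=0$. Thus $b_h$ depends only on the class of $h$ in the commutative group $\Pi_1/\Pi_0$. The equality $b_{hk}=b_{kh}$ reads
$$
(\chi_h-1)\,b_k=(\chi_k-1)\,b_h .
$$
Therefore $B=b_h/(\chi_h-1)$ does not depend on the choice of $h$ with $\chi_h\neq1$, and $b_k=(\chi_k-1)B$ for all $k\in\Pi_1$. The function $B(\xi)$ is holomorphic outside $Z$. It is meromorphic in $\C^*$, since $\chi_h$ is not constant in $\xi$ when $\tau_h\neq0$. The required primitive is $\psi=\psi_0+B$, and so
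\begin{equation}\label{formulaphi}
\phi_\bv=e_\xi\,(\psi_0+B).
\end{equation}
Finally, let $h\in\Pi$. The function $p\mapsto\phi_\bv(hp,\xi)$ is $\Pi_1$-invariant, because $\Pi_1$ is normal. By \eqref{pullback} it satisfies \eqref{defphi} with $(\bv^h,a_h\xi)$ in place of $(\bv,\xi)$. Uniqueness gives \eqref{equivariance}.
\end{proof}

Each factor in \eqref{formulaphi} can have essential singularities at $\xi=0$ and $\xi=\infty$. The compactness of $S$ forces them to cancel.

\begin{prop}\label{growth}
There is a constant $C$ such that
$$
|\phi_\bv(p,\xi)|\leq C\,\|\bv\|\,\max(|\xi|,|\xi|^{-1})^{d+1}
$$
for all $\bv\in W$, all $p\in\tS$ and all $\xi$ with $|\xi|\geq2$ or $0<|\xi|\leq\frac12$.
\end{prop}

\begin{proof}
Fix $\rho$ with $\rho\geq2$ or $0<\rho\leq\frac12$, and let
$$
M=\sup\big\{\,|\phi_\bv(p,\xi)|\ \big|\ p\in\tS,\ |\xi|=\rho,\ \bv\in W,\ \|\bv\|\leq1\,\big\}.
$$
By \eqref{equivariance} the supremum does not change if we restrict $p$ to the set $F$ of Proposition \ref{geometry}. There $e_\xi$ and $\psi_0$ are bounded, and $B$ has no pole on $|\xi|=\rho$. Hence $M<\infty$.

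Take $p$, $\xi$ and $\bv$ as in the definition of $M$. Since $|\rho-\rho^{-1}|\geq\frac32$, formula \eqref{modulus} gives an open arc of unit vectors $\zeta$ such that $|e_\xi(t\zeta)|\geq e^{\kappa t/2}$ for all $t\geq0$. By Proposition \ref{geometry} we can choose $\zeta$ in this arc so that the straight segment $p_t$, $0\leq t\leq1$, with $z(p_t)=z(p)+t\zeta$ and initial point $p$ exists in $\tS$. Integrating \eqref{defphi} along it, we get
$$
\phi_\bv(p,\xi)=\frac{\phi_\bv(p_1,\xi)}{e_\xi(\zeta)}
-\sum_{j=0}^d\xi^j\int_0^1\frac{\zeta\,\partial v_j(p_t)-c\,\xi^{-1}\bar\zeta\,v_j(p_t)}{e_\xi(t\zeta)}\,dt .
$$
We apply the first part of Proposition \ref{geometry} to a basis of $V$ and conclude that
$$
M\leq e^{-\kappa/2}M+C'\max(\rho,\rho^{-1})^{d+1},
$$
where $C'$ does not depend on $\rho$. As $M$ is finite, the statement follows.
\end{proof}

\begin{prop}\label{vanishing}
If all the periods of a Laurent polynomial $\bv$ are identically zero, then $\bv(D)$ is an exponential polynomial.
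\end{prop}

\begin{proof}
Multiplying $\bv$ by a power of $\xi$ changes neither the hypothesis nor the conclusion. We may thus assume that $\bv\in W$, for suitable $V$ and $d$. Let
$$
Q(\xi)=\xi^{d+1}\prod_{\xi_0\in Z}(\xi-\xi_0)^n,
$$
where $n$ bounds the orders of the poles in Proposition \ref{primitive}. By Proposition \ref{growth} and Liouville's theorem, $Q(\xi)\phi_\bv(p,\xi)$ is a polynomial in $\xi$, whose degree is bounded independently of $p$. Its coefficients are smooth functions of $p$, by Cauchy's formula. The $dz$-component of \eqref{defphi}, multiplied by $c^{-1}e_\xi Q(\xi)$, is
\begin{equation}\label{resolvent}
(D-\xi)\big(Q(\xi)\phi_\bv\big)=Q(\xi)\sum_j\xi^jDv_j .
\end{equation}
Both sides are polynomials in $\xi$ with coefficients in $C^\infty(\tS)$. We apply to them the linear map $\sum_j\xi^j\varphi_j\mapsto\sum_jD^j\varphi_j$, where $D=c^{-1}\partial$. It sends the left hand side of \eqref{resolvent} to zero, and the right hand side to $Q(D)D\big(\bv(D)\big)$. We conclude with Proposition \ref{exppoly}.
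\end{proof}

\subsection{The group of periods}

Let $f_1,\ldots,f_r$ be as in Theorem \ref{joint}. We write
$$
f_i=\sum_\lambda\bu_{i,\lambda}(D),
$$
where $\lambda$ runs through a finite set of eigenvalues. In each summand, $D$ and $e_\xi=e_{\lambda,\xi}$ are those attached to $\lambda$. For $z_0\in\C$ and $g\in\Pi_0$, let $\sigma_g(z_0)\in\C^r$ be the vector with entries
$$
\sigma_{g,i}(z_0)=\sum_\lambda\oint\varpi_g(\bu_{i,\lambda},\xi)\,e_{\lambda,\xi}(z_0)\,\frac{d\xi}{2\pi i\xi},\qquad i=1,\ldots,r.
$$
The map $g\mapsto\sigma_g(z_0)$ is a homomorphism from $\Pi_0$ to $\C^r$.

\begin{prop}\label{span}
For every $z_0\in\C$, the vectors $\sigma_g(z_0)$, $g\in\Pi_0$, span $\C^r$ over $\C$.
\end{prop}

\begin{proof}
Assume that $\sum_i\ell_i\,\sigma_{g,i}(z_0)=0$ for all $g\in\Pi_0$, and put $\bv_\lambda=\sum_i\ell_i\bu_{i,\lambda}$. Fix $g$. We apply the assumption to the elements $hgh^{-1}$, $h\in\Pi_1$, and we get from \eqref{conjugate}
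\begin{equation}\label{fourier}
\sum_\lambda\oint\varpi_g(\bv_\lambda,\xi)\,e_{\lambda,\xi}(z_0)\,e_{\lambda,\xi}(\tau)^{-1}\,\frac{d\xi}{2\pi i\xi}=0,\qquad\tau\in\Lambda .
\end{equation}
Let $K\subset\R^2$ be the union of the circles $|k|^2=\lambda$. We parametrize each of them by $k=\sqrt\lambda\,\bar\xi$, and we give it the complex measure $\varpi_g(\bv_\lambda,\xi)\,e_{\lambda,\xi}(z_0)\,d\xi/(2\pi i\xi)$. This defines a measure $\mu$ on $K$ without atoms. Formula \eqref{fourier} says that $\int e^{-ik\cdot\tau}d\mu(k)=0$ for all $\tau\in\Lambda$. Hence all Fourier coefficients of the image of $\mu$ in the torus $\R^2/\Lambda^*$ vanish, and this image is zero.

Only finitely many translates of $K$ by non-zero elements of $\Lambda^*$ meet $K$. Each of them meets it in a finite set, because two circles with different centres have at most two common points. The projection $K\to\R^2/\Lambda^*$ is therefore injective outside a finite set, and so $\mu=0$. Thus $\varpi_g(\bv_\lambda,\xi)$ vanishes for $|\xi|=1$, and hence identically.

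This holds for all $g$ and all $\lambda$. By Proposition \ref{vanishing}, the function $\sum_i\ell_if_i=\sum_\lambda\bv_\lambda(D)$ is an exponential polynomial. The hypothesis of Theorem \ref{joint} gives $\ell_1=\cdots=\ell_r=0$.
\end{proof}

\subsection{Algebraic independence}

\begin{proof}[Proof of Theorem \ref{joint}]
We use the coordinates $z=x+iy$, $w=x-iy$ on $\C^2$. After clearing denominators, a relation over $\cM$ takes the form
$$
R(z,\bar z,f_1,\ldots,f_r)=0\quad\text{on }\Omega,
$$
where $R(z,w,X_1,\ldots,X_r)$ is a polynomial in the $X_i$ whose coefficients are entire functions of $(z,w)$. Let $\hat f_i$ be the sum over $\lambda$ of the extensions given by Proposition \ref{continuation}. The function $R(z,w,\hat f_1,\ldots,\hat f_r)$ is holomorphic on $\tS\times\tS$ and vanishes on an open piece of the diagonal, so it is zero. Let $p\in\Omega$, $z_0=z(p)$ and $f=(f_1,\ldots,f_r)$. Evaluating at $(gp,p)$ and using \eqref{monodromy}, we obtain
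$$
R\big(z_0,\bar z_0,f(p)+\sigma_g(z_0)\big)=0,\qquad g\in\Pi_0 .
$$
By Proposition \ref{span}, the group of the vectors $\sigma_g(z_0)$ contains a basis of $\C^r$, and with it all integer combinations of this basis. A polynomial in $r$ variables which vanishes on $\Z^r$ is zero. Hence all coefficients of $R$ vanish at $(z_0,\bar z_0)$. Since $p\in\Omega$ is arbitrary, $R=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Up to non-zero constants, the functions \eqref{jets} are the $D^ju$, $j\in\Z$. A non-trivial linear combination of them is $Q(D)u$, for a non-zero Laurent polynomial $Q$. If it were an exponential polynomial, then by Proposition \ref{exppoly} a non-zero Laurent polynomial in $D$ would annihilate $u$, and $u$ would be trigonometric. Theorem \ref{joint} now shows that the functions \eqref{jets} are algebraically independent over $\cM$. In particular, they generate a field of infinite transcendence degree over $\C$.

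Modulo the differential ideal generated by \eqref{helm2}, all mixed derivatives can be eliminated, and any differential polynomial becomes a polynomial in the variables \eqref{jets}. If it vanishes at $u$, this polynomial is zero.
\end{proof}

\section{The Dirichlet problem}

In this section we deduce Corollary \ref{dirichlet}. By Theorem \ref{main} we only have to describe the trigonometric eigenfunctions. This is done by the usual reflection argument, compare \cite{McCartin,Rowlett}. We use two classical facts. A discrete group generated by reflections of the plane permutes its chambers simply transitively, and a bounded chamber is a rectangle or one of the triangles \eqref{lame}, see \cite{Coxeter}. Every Dirichlet eigenfunction of such a chamber extends to a trigonometric function which is odd under all reflections of the group, see \cite{Berard}.

\begin{proof}[Proof of Corollary \ref{dirichlet}]
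Let $u$ be a trigonometric Dirichlet eigenfunction of $P$, regarded as a function on the plane. It vanishes on the whole line through each side, and so it is odd under the reflection in this line. Thus $u\circ\gamma=\det(\gamma)\,u$ for all $\gamma\in G$.

Assume that $G$ is not discrete. Its closure then contains a one-parameter group of rotations or of translations, and $u$ is invariant under it. A trigonometric solution of \eqref{helm} which is invariant under all rotations about a point is zero, because it has only finitely many wave vectors. A function which is invariant under all translations in one direction, and vanishes on a transversal line, is also zero. This contradiction proves 3.

Assume now that $G$ is discrete. The boundary of $P$ lies on mirrors, so the closure of $P$ is the union of $m(P)$ closed chambers. Let $A$ be one of these chambers. A trigonometric eigenfunction of $P$ vanishes on all mirrors, and so it is the odd extension of a Dirichlet eigenfunction of $A$. Conversely, every such extension is a trigonometric Dirichlet eigenfunction of $P$. By Weyl's law for $A$ and for $P$, their density is $\mathrm{area}(A)/\mathrm{area}(P)=1/m(P)$. This proves 2.

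If $2\leq m(P)<\infty$, some mirror meets the connected open set $P$. The ground state has no zero in $P$, so it is not trigonometric. If $m(P)=1$, then $P=A$ is a rectangle or one of the triangles \eqref{lame}. Conversely, each of these polygons is a chamber of its own reflection group. Together with 3 this proves 1.
\end{proof}

Let us justify Table \ref{tab}. The sides of the L-shape generate the reflection group of the square grid. The sides of the rhombus and of the hexagon lie on a triangular grid, and at a vertex of angle $2\pi/3$ the third line of the grid is also a mirror. The chamber is then an equilateral triangle with the same side length. For a regular $n$-gon, $G$ is normalized by a rotation of order $n$. If $G$ is discrete, this rotation preserves its lattice of translations, and so $n\in\{3,4,6\}$. Finally, an angle outside $\pi\mathbb{Q}$ gives a rotation of infinite order in $G$.

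\section{Main example}

We finish with the L-shaped membrane
$$
P=\big((0,2)\times(-1,0)\big)\cup\big((0,1)\times(-1,1)\big),
$$
whose eigenvalues were computed in \cite{FHM}. Here one period can be written down in terms of the values and normal derivatives of $u$ on the line $y=0$.

Let $u$ be a Dirichlet eigenfunction. Odd reflection in the vertical sides extends $u$ from the lower rectangle to a function $u^-$ on the strip $-1<y<0$, which has period $4$ in $x$. In the same way it extends from the upper square to a function $u^+$ on the strip $0<y<1$, which has period $2$. Consider the path which goes from $(0,0)$ to $(4,0)$ just below the $x$-axis and comes back just above it. It defines a closed loop in the surface $S^\circ$ of \S\ref{unfold}. This loop has trivial holonomy, and so it gives an element $g\in\Pi_0$. Let
$$
j_0(x)=(u^--u^+)(x,0),\qquad j_1(x)=\Big(\frac{\partial u^-}{\partial y}-\frac{\partial u^+}{\partial y}\Big)(x,0).
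$$
Both jumps vanish on $(0,1)$ and on $(3,4)$. On $(1,3)$ we have $u^-(x,0)=0$, and hence
$$
j_0(x)=u(2-x,0)\quad(1\leq x\leq2),\qquad j_0(x)=-u(x-2,0)\quad(2\leq x\leq3).
$$
The gradient bound in the proof of Proposition \ref{geometry} allows us to move the path onto the axis. After an integration by parts, \eqref{eta} gives
$$
\varpi_g(u,\xi)=\frac12\int_1^3e^{-c(\xi+\xi^{-1})x}\Big(c\,(\xi-\xi^{-1})\,j_0(x)-i\,j_1(x)\Big)\,dx ,
$$
and therefore
$$
\varpi_g(u,\xi)-\varpi_g(u,\xi^{-1})=c\,(\xi-\xi^{-1})\int_1^3e^{-c(\xi+\xi^{-1})x}\,j_0(x)\,dx .
$$
The last integral is the Fourier--Laplace transform of $j_0$. This period can thus vanish identically only if $u$ vanishes on the segment $(0,1)\times\{0\}$, which separates the upper square from the rest of $P$. This is the case for the eigenfunctions $\sin(\pi ax)\sin(\pi by)$, where $a,b$ are positive integers. It is not the case for the ground state, which is positive on that segment.

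\end{document}
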